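\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage{amsfonts,amssymb,amsmath,amsthm}
\numberwithin{equation}{section}
\def\E{\mathbb{E}}
\def\P{\mathbb{P}}
\def\R{\mathbb{R}}
\def\N{\mathbb{N}}
\def\Z{\mathbb{Z}}
\def\C{\mathbb{C}}
\def\1{\mathbf{1}}
\def\cL{\mathcal{L}}
\def\cF{\mathcal{F}}
\def\cZ{\mathcal{Z}}
\def\cG{\mathcal{G}}
\def\cD{\mathcal{D}}
\def\cV{\mathcal{V}}
\def\e{\varepsilon}
\def\bu{\bullet}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{remark}
\newtheorem{rem}{Remark}

\begin{document}

\title{Fluctuations and genealogy of the Fleming-Viot process\\ at the minimal quasi-stationary distribution}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We determine the joint scaling limit, on the time scale $\log^3N$, of the number of rebirths and of the genealogy of the stationary Fleming-Viot process with constant drift toward the origin. For Brownian particles, we obtain the L\'evy process and the Bolthausen-Sznitman coalescent predicted for noisy fronts by Brunet, Derrida, Mueller and Munier. For random walks, this picture fails whatever the bias: there is a periodic family of limit points, and none of them has Bolthausen-Sznitman genealogy.
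\end{abstract}

\section{Introduction}

Let $h\geq0$ and let $(X_t)_{t\geq0}$ be the Markov process on $h\Z$ (on $\R$ if $h=0$) with generator
\[
\cL f(x)=\begin{cases}
\dfrac{e^{-h}(f(x+h)-f(x))+e^{h}(f(x-h)-f(x))}{2h^2}&\text{if }h>0,\\[6pt]
\frac12f''(x)-f'(x)&\text{if }h=0.
\end{cases}
\]
We kill it at its hitting time $\tau_\partial$ of $0$, so that it lives in $E=\{h,2h,\ldots\}$ or $E=(0,\infty)$. Up to a change of units, this covers all Brownian motions and nearest-neighbour walks with a constant drift toward the origin. A probability measure $\nu$ on $E$ is \textit{quasi-stationary} if $\P_\nu(X_t\in\cdot\mid t<\tau_\partial)=\nu$ for all $t$. There are infinitely many of them. The \textit{minimal} one, which has the largest absorption rate $\lambda_0$, is
\[
\nu_{QSD}(dx)=2\lambda_0\,xe^{-x}\,m(dx),\qquad \lambda_0=\frac{\cosh h-1}{h^2}\quad(\lambda_0=\tfrac12\text{ if }h=0),
\]
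where $m$ is $h$ times the counting measure, or Lebesgue measure if $h=0$.

The Fleming-Viot process is known or expected to select $\nu_{QSD}$. The purpose of this paper is to describe the selected state: how it fluctuates, and how its particles are related. The system $(X^1,\ldots,X^N)$ obeys the following rules:
\begin{itemize}
\item[-] the particles move independently with generator $\cL$;
\item[-] a particle reaching $0$ is at once moved onto one of the other $N-1$ particles, chosen uniformly; we call this a \textit{rebirth};
\item[-] the reborn particle inherits the ancestral line of the particle on which it lands.
\end{itemize}
This process is well defined and has a unique invariant law, for $N\geq2$ if $h=0$ \cite{V11,Tough} and for $N$ large if $h>0$ \cite{AT}. We always consider its stationary version, indexed by $t\in\R$. We write $\mu_t$ for its empirical measure and $J(s,t]$ for the number of rebirths during $(s,t]$. The flux $J(0,t]/(Nt)$ is the usual estimator of $\lambda_0$.

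\medskip
The system goes back to \cite{BHIM,BHM}. Selection of the minimal quasi-stationary distribution was proved for Galton-Watson processes in \cite{AFGJ}, for some birth and death processes in \cite{V15}, and by Champagnat and Villemonais \cite{CV} under a general Lyapunov condition, with an error polynomial in $1/N$. That condition forces exponential convergence of the conditional laws and excludes our processes. For those, Tough \cite{Tough} proved selection when $h=0$, without a rate, and Mari\'c \cite{Maric} gave numerical evidence when $h>0$. The known fluctuation theorems are Gaussian, and concern a fixed time horizon \cite{CDGR} or a finite state space \cite{LPR}.

Groisman and Jonckheere \cite{GJ} argued that this selection is the same phenomenon as the selection of the minimal speed by a noisy Fisher-KPP front. Brunet and Derrida \cite{BD} recently pursued the analogy, and derived a correction of order $\log^{-2}N$ to the flux from a cut-off approximation. For noisy fronts, Brunet, Derrida, Mueller and Munier \cite{BDMM1,BDMM2} predicted much more. On the time scale $\log^3N$, the position should follow a universal L\'evy process and the genealogy should be the Bolthausen-Sznitman coalescent \cite{BS}. The closest rigorous results are those of Berestycki, Berestycki and Schweinsberg \cite{BBS}, who found this genealogy for branching Brownian motion with absorption, and of Maillard \cite{Maillard}, who found the L\'evy process for branching Brownian motion with selection started from a prepared initial law. See also \cite{Schw} for a model of adaptation. The proofs in \cite{BBS,Maillard} rest on independence or on monotone couplings, and the Fleming-Viot process has neither.

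We prove that both predictions hold, jointly and in stationarity, for the Brownian Fleming-Viot process. We also prove that they are \textit{false} for every biased random walk. A Fleming-Viot front does not move with respect to the lattice, and the lattice remains visible in the limit.

The scale $L$ below, the sine weights and the role of Neveu's branching mechanism come from \cite{BDMM1,BBS,BLG}, and the weights $(1-1/N)^{J}$ come from \cite{V14}. Two further tools replace independence and monotonicity. The first is a formula which recovers the flux from the first sine mode of the particle cloud (Lemma~\ref{lem:mass}). The second is a product functional on which rebirths have almost no mean effect, whatever their rate.

Section~\ref{sec:main} contains the statements, Section~\ref{sec:ex} makes them explicit for the two models, and Section~\ref{sec:proofs} gives the proofs.

\section{Main results}
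\label{sec:main}

We first construct the limit. Consider a branching process without killing, started from one particle at $0$, whose particles move with generator $\cL$ and split in two at rate $\lambda_0$. Let $x_i(t)$ be their positions. Almost surely, $\sum_ie^{x_i(t)}\to0$ and the derivative martingale $-\sum_ix_i(t)e^{x_i(t)}$ has a limit in $(0,\infty)$ \cite{LS,BK}.

\begin{prop}
\label{prop:wave}
There is a positive multiple $W$ of this limit such that $u(y)=1-\E\exp(-e^yW)$ satisfies
\begin{equation}
\label{eq:wave}
u(y)=(b(y)-y)e^y+O(y^2e^{2y})\quad\text{as }y\to-\infty,
\end{equation}
where $b$ is smooth and $h$-periodic if $h>0$, and constant if $h=0$. For each $\zeta\in\R$, there are a number $\gamma_\zeta$ and a measure $\varpi_\zeta$ on $(0,\infty)$ integrating $1\wedge z^2$ such that, for $\theta>0$,
\begin{equation}
\label{eq:Psi}
\Psi_\zeta(\theta):=\theta\big(\log\theta-b(\log\theta-\zeta)\big)=\int\Big(e^{-\theta z}-1+\frac{\theta z}{1+z}\Big)\varpi_\zeta(dz)-\gamma_\zeta\theta .
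\end{equation}
\end{prop}

Fix $n\geq2$ and take a Poisson point process on $\R_+\times(0,\infty)$ with intensity $dt\,\varpi_\zeta(dz)$. It drives two processes. The first is a $\Lambda$-coalescent $\Pi$ \cite{Pitman} on the partitions of $\{1,\ldots,n\}$, started from singletons: at an atom $(t,z)$, each block is chosen independently with probability $z/(1+z)$, and the chosen blocks merge. The second is the L\'evy process $Y$ which jumps by $-\log(1+z)$ at the same atoms and satisfies, for $s\in i\R$,
\[
\log\E e^{sY_1}=\int\Big((1+z)^{-s}-1+\frac{sz}{1+z}\Big)\varpi_\zeta(dz)-s\gamma_\zeta .
\]

We now turn to the particle system. Define the scales $L$ and $T$ by
\begin{equation}
\label{eq:L}
T=L^3/\pi^2,\qquad e^L=\lambda_0NT,
\end{equation}
taking the large solution, so that $L=\log N+3\log\log N+\log(\lambda_0/\pi^2)+o(1)$. Sample $n$ distinct particles uniformly at time $0$. Let $\Pi^N_t$ be the partition of the sample according to ancestors at time $-tT$, and set
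\[
Y^N_t=\frac1NJ(-tT,0]-\Big(\lambda_0+\frac{\pi^2}{2L^2}\Big)tT .
\]

\begin{thm}
\label{thm:limit}
Let $N\to\infty$. If $h>0$, do so along a sequence such that $L\to\zeta$ modulo $h$. Then the finite-dimensional distributions of $(Y^N_t,\Pi^N_t)_{t\geq0}$ converge to those of $(Y_t,\Pi_t)_{t\geq0}$.
\end{thm}

The Bolthausen-Sznitman coalescent corresponds to the measure $z^{-2}dz$. Our second theorem says when it appears.

\begin{thm}
\label{thm:lattice}
If $h=0$, then $\varpi_\zeta(dz)=z^{-2}dz$. If $h>0$, then $b$ is not constant. In that case no $\varpi_\zeta$ is a multiple of $z^{-2}dz$, and the rate at which two given blocks of $\Pi$ merge is a non-constant function of $\zeta$.
\end{thm}

Since $L$ tends to infinity with vanishing increments, every phase $\zeta$ is reached along some sequence. So for $h>0$ even the rescaled coalescence time of two particles has no limit in law.

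\begin{rem}
These are statements about convergence in law. We do not prove convergence of the moments of $Y^N$.
\end{rem}

\section{Examples}
\label{sec:ex}

\subsection{Brownian motion with constant drift}

Let $h=0$. The drift $-c$ reduces to the drift $-1$ by multiplying space by $c$ and time by $c^2$.

\begin{prop}
The genealogy $\Pi^N$ converges to the Bolthausen-Sznitman coalescent, jointly with $Y^N$, whose limit satisfies
\[
\log\E e^{sY_1}=s\big(\psi(1+s)-b\big),
\]
where $\psi$ is the digamma function. For $k\geq2$, the $k$-th cumulant of $Y_1$ is $(-1)^kk!\sum_{j\geq1}j^{-k}$.
\end{prop}

Indeed, with $\gamma$ denoting Euler's constant,
\begin{align*}
\int_0^\infty\Big(e^{-\theta z}-1+\frac{\theta z}{1+z}\Big)\frac{dz}{z^2}&=\theta(\log\theta+\gamma-1),\\
\int_0^\infty\Big((1+z)^{-s}-1+\frac{sz}{1+z}\Big)\frac{dz}{z^2}&=s(\psi(1+s)+\gamma-1).
\end{align*}
Up to sign, these are the cumulants predicted in \cite{BDMM1}. Over a time $tT$, the flux equals $\frac12+\frac{\pi^2}{2L^2}$ plus a non-Gaussian term of order $\log^{-3}N$. Two particles have a common ancestor after an asymptotically exponential time of mean $T$. In this sense, the effective size of the system is of order $\log^3N$ rather than $N$.

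\subsection{Birth and death processes with constant rates}

Consider the process on $\{1,2,\ldots\}$ with birth rate $\mathsf b$ and death rate $\mathsf d>\mathsf b$, killed when it jumps to $0$. This is a process with soft killing, at rate $\mathsf d$ in state $1$. The criterion of \cite{CV} covers it only if this last rate is lowered below $(\sqrt{\mathsf d}-\sqrt{\mathsf b})^2$.

\begin{prop}
Let $h=\frac12\log(\mathsf d/\mathsf b)$, and measure time in units of $T/(2h^2\sqrt{\mathsf{bd}})$. The limit points of the genealogy are the $\Lambda$-coalescents associated with $\varpi_\zeta$, $\zeta\in[0,h)$. None of them is a linear time change of the Bolthausen-Sznitman coalescent.
\end{prop}

This follows from Theorems~\ref{thm:limit} and~\ref{thm:lattice} after rescaling. By \eqref{eq:second} below, the average of $\varpi_\zeta$ over a period is $z^{-2}dz$. So the universal prediction is correct on average over the phase, and wrong for each phase.

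\section{Proofs}
\label{sec:proofs}

The constants $c,C>0$ depend only on $h$ unless stated otherwise. We write ``w.h.p.'' for ``with probability tending to one as $N\to\infty$'', and use $O_P$ and $o_P$ in the usual sense. If $h=0$, $\Delta v=v''$ and $|\nabla v|=|v'|$. If $h>0$, $\Delta$ is the second difference quotient with step $h$, and $|\nabla v|$ is the larger modulus of the two first difference quotients. In both cases,
\begin{equation}
\label{eq:conj}
\cL(e^xv)=e^x\big(\tfrac12\Delta v-\lambda_0v\big).
\end{equation}

\subsection{Proof of Proposition~\ref{prop:wave}}

Start with $W$ equal to the limit itself. The branching property gives $W=\sum_ie^{x_i(t)}W_i$ with independent copies $W_i$, hence $1-u(y)=\E\prod_i(1-u(y+x_i(t)))$. Differentiating at $t=0$, we get
\begin{equation}
\label{eq:KPP}
\cL u+\lambda_0u(1-u)=0\quad\text{on }\R .
\end{equation}
Moreover, $u$ increases from $0$ to $1$. The function $k=e^{-y}u$ is non-increasing, by concavity of $\theta\mapsto1-\E e^{-\theta W}$, and solves $\Delta k=2\lambda_0uk$. Since $u(-\infty)=0$, comparison with $\Delta k=\eta k$ for small $\eta$ gives $k=O(e^{|y|/4})$ at $-\infty$, so $\Delta k=O(e^{y/2})$. Integrate or sum this twice, and substitute the result in the equation. This gives
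\[
k(y)=-a(y)y+b(y)+O(y^2e^y),
\]
with $a,b$ bounded and $h$-periodic (constant if $h=0$). Monotonicity of $k$ forces $a$ to be constant. If $a$ were zero, $\Delta k>0$ would make $k$ increase, so $a>0$. Replacing $W$ by $W/a$ gives \eqref{eq:wave}. If $h=0$, the same bound holds for the first two derivatives of the remainder.

By \eqref{eq:wave}, $\Psi_\zeta(\theta)$ is the limit of $e^{-y}\E[e^{-\theta e^yW}-1]-\theta y$ as $y\to-\infty$ in $h\Z-\zeta$ (in $\R$ if $h=0$). These are Laplace exponents of infinitely divisible laws without negative jumps. Since $\Psi_\zeta(0+)=0$, the same holds for $\Psi_\zeta$. There is no Gaussian part because $\Psi_\zeta(\theta)=o(\theta^2)$ at infinity. This proves \eqref{eq:Psi}, and hence the smoothness of $b$.

\subsection{Preliminary estimates}

Let $\phi_\ell(x)=\frac\ell\pi\sin(\pi x/\ell)\1_{x\leq\ell}$. The sine is an eigenfunction of $-\frac12\Delta$, with eigenvalue $\omega_\ell=(1-\cos(\pi h/\ell))/h^2$, or $\pi^2/(2\ell^2)$ if $h=0$. If $\ell-L=o(L)$, then
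\begin{equation}
\label{eq:compare}
\omega_\ell-\omega_L=-(1+o(1))\frac{\ell-L}T,\qquad|\phi_\ell(x)-\phi_L(x)|\leq C|\ell-L|\frac xL .
\end{equation}
Distinguishing $x\geq\ell-\alpha$ from $x<\ell-\alpha$, we also have
\begin{equation}
\label{eq:split}
x/\ell\leq C\big(\phi_\ell(x)/\alpha+e^{(x-\ell)/\alpha}\big)\qquad(0\leq x\leq\ell,\ 1\leq\alpha\leq\ell).
\end{equation}
We set
\[
A_t=J(0,t]\log\frac N{N-1},\qquad q_t=e^{(\lambda_0+\omega_L)t-A_t},\qquad\Gamma_t=q_t\sum_{i=1}^Ne^{X^i_t-L}\delta_{X^i_t},
\]
and $V_t=\Gamma_t(x)/q_t$, $Z_t=\Gamma_t(\phi_L)/q_t$. The last two are functions of the configuration, hence stationary. Since $A$ is non-decreasing, $q_t\leq e^{C(t-s)}q_s$ for $s\leq t$. We use this to pass from a grid of times to all times.

A \textit{marking with barrier} $\ell\in E\cup\{\infty\}$ is an $\cF_0$-measurable set of particles lying below $\ell$ at time $0$. The filtration may contain extra randomness, independent of the future evolution. Marks are inherited at rebirths, and a mark is erased when its particle reaches $\ell$. We write $\Gamma^\bu,\mu^\bu,Z^\bu$ for the contributions of the marked particles. Note that $\Gamma^\bu_t(1)\leq\Gamma^\bu_t(x)+q_t$ for large $N$.

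\begin{lem}
\label{lem:mart}
Let $v_t(x)$ vanish at $x=0$ and be $C^1$ in $t$; if $h=0$, let it be $C^1$ and piecewise $C^2$ in $x$. Set $\cD v=\partial_tv+\frac12\Delta v+\omega_Lv$. Then
\[
M_t=\Gamma^\bu_t(v_t)-\Gamma^\bu_0(v_0)-\int_0^t\Gamma_s^\bu(\cD v_s)ds+\sum_{\text{erasures }s\leq t}q_se^{\ell-L}v_s(\ell)
\]
is a local martingale. If $\ell=\infty$ or $v_t(\ell)\equiv0$, then for any bounded stopping time $\tau$, conditionally on $\cF_0$,
\[
\E\sup_{t\leq\tau}M_t^2\leq Cq_0\Gamma^\bu_0(e^{x-L}v_0^2)+C\,\E\int_0^\tau q_s\Gamma^\bu_s\big(e^{x-L}(v_s^2+|\nabla v_s|^2+|v_s\cD v_s|)\big)ds .
\]
The same holds with a stopping time in place of the initial time $0$.
\end{lem}

\begin{proof}
We adapt \cite{V14,CDGR}. Let $f_i=e^{X^i-L}v(X^i)$ if $i$ is marked, and $f_i=0$ otherwise. View an absorption as two steps: the move to $0$, which makes $f_i=0$, and the rebirth. Outside rebirths, It\^o's formula and \eqref{eq:conj} give the stated drift. A rebirth multiplies $q$ by $1-1/N$ and the conditional mean of $\sum f_i$ by $N/(N-1)$. It is therefore centred.

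Let $D=q^2\sum f_i^2$. At a rebirth, the increment of $M$ has conditional variance at most $D/N$, while $D$ decreases by $D/N$ in conditional mean. Since $D\geq0$, the rebirths contribute to $\E M^2$ at most $D_0$ plus the expected drift of $D$ outside rebirths. This drift and the remaining bracket of $M$ are both bounded by $C$ times the integral in the statement. Localisation and Doob's inequality conclude.
\end{proof}

In particular, $\cV_t=e^{-\omega_Lt}\Gamma_t(x)=e^{\lambda_0t-A_t}V_t$ is a positive supermartingale given $\cF_0$. Hence, for fixed $R$,
\begin{equation}
\label{eq:doob}
\sup_{t\leq RL^2}\Gamma_t(x)=O_P(V_0).
\end{equation}

\begin{lem}
\label{lem:origin}
W.h.p., $\mu_t((0,2/L])\leq C/L$ for all $t\in[0,L^4]$.
\end{lem}

\begin{proof}
This is trivial if $h>0$. Let $h=0$ and fix $s$. As in \cite{V11}, $X^i$ dominates the reflected Brownian motion with drift $-1$ started from $0$ at time $s-1$ and driven by the same noise. These $N$ processes are independent. Each goes below $2/L$ during $[s,s+L^{-3}]$ with probability at most $C/L$. Apply Hoeffding's inequality and a union bound over $s\in L^{-3}\N$.
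\end{proof}

Let $\tau_0$ be the first time the bound of Lemma~\ref{lem:origin} fails. Before $\tau_0$ we have $V_t\geq L^{-5}$, and so $q_t\leq L^5\Gamma_t(x)$.

\begin{lem}
\label{lem:strip}
Consider a marking with barrier $\ell=L+O(1)$, and let $\e(1+|\ell-L|)\leq1$. Then $\cZ_t=e^{(\omega_\ell-\omega_L)t}\Gamma^\bu_t(\phi_\ell)$ is a non-negative local martingale. For $1\leq\alpha\leq\ell$ and stopping times $\sigma\leq\sigma'\leq2\e T$,
\begin{multline}
\label{eq:green}
\E\Big[\Gamma^\bu_{\sigma'}(x/\ell)+\sum_{\text{erasures }s\in(\sigma,\sigma']}q_se^{\ell-L}+\frac1{\alpha^2}\int_\sigma^{\sigma'}\Gamma^\bu_s(e^{(x-\ell)/\alpha})ds\Bigm|\cF_\sigma\Big]\\
\leq C\big(\Gamma^\bu_\sigma(x/\ell)+\e\cZ_\sigma\big).
\end{multline}
If $q\leq K$ up to a stopping time $\tau\leq2\e T$, then
\begin{equation}
\label{eq:var}
\E\big[\sup\nolimits_{t\leq\tau}(\cZ_t-\cZ_0)^2\mid\cF_0\big]\leq CKe^{\ell-L}\big(\e\cZ_0+(V_0+1)/L\big).
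\end{equation}
\end{lem}

\begin{proof}
The first claim follows from Lemma~\ref{lem:mart}. The function $g(x)=\frac2\pi\sin\frac{\pi x}\ell-\frac x\ell\cos\frac{\pi x}\ell$ is comparable to $x/\ell$ on $[0,\ell]$. Differentiating the eigenvalue equation in $\ell$ gives $(\frac12\Delta+\omega_\ell)g=-(\partial_\ell\omega_\ell)\phi_\ell$. By convexity, $0\leq e^{(x-\ell)/\alpha}-e^{-\ell/\alpha}\leq x/\ell$. So, for $C'$ large, $v=C'g-e^{(x-\ell)/\alpha}+e^{-\ell/\alpha}$ satisfies
\[
x/\ell\leq v\leq Cx/\ell,\qquad(\tfrac12\Delta+\omega_\ell)v\leq C\phi_\ell/T-e^{(x-\ell)/\alpha}/(2\alpha^2).
\]
Lemma~\ref{lem:mart} applied to $e^{(\omega_\ell-\omega_L)t}v$ gives \eqref{eq:green}, since the prefactor stays between two constants. Finally, $e^{x-L}(\phi_\ell^2+|\nabla\phi_\ell|^2)\leq Ce^{\ell-L}e^{(x-\ell)/2}$. So \eqref{eq:var} follows from Lemma~\ref{lem:mart} and from \eqref{eq:green} with $\alpha=2$.
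\end{proof}

For $\ell\in E\cup\{\infty\}$, let $P^\ell_r$ be the semigroup of $\frac12\Delta$ killed at $0$ and $\ell$, and $p^\ell_r$ its density with respect to $m$. The sine expansion and $|\sin kz|\leq k|\sin z|$ give, for $r\geq\ell^2$,
\begin{equation}
\label{eq:heat}
e^{\omega_\ell r}p^\ell_r(x,y)=\frac{2\pi^2}{\ell^3}\phi_\ell(x)\phi_\ell(y)\big(1+O(e^{-cr/\ell^2})\big).
\end{equation}
The $r$-derivative of the error factor is $O(\ell^{-2}e^{-cr/\ell^2})$. The sine transform likewise gives $p^\infty_r(x,y)\leq Cx/r$. Finally, the derivatives or difference quotients of order $k\leq4$ of the free kernel at a point $z$ with $|z|\geq10h$ are $O(|z|^{-k-1})$, uniformly in $r$. This follows from $k+1$ integrations by parts in the Fourier integral.

Fix a smooth $\chi:\R_+\to[0,1]$ equal to $1$ on $[2/L,L/4]$, vanishing outside $[1/L,L/3]$, and with $|\chi'|\leq CL$. Let $f_*=\lambda_0Te^{-x}\chi$. By \eqref{eq:L},
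\begin{equation}
\label{eq:fstar}
\Gamma^\bu_t(f_*)=q_t\mu^\bu_t(\chi),\qquad\int f_*\phi_\ell\,dm\sim T/2\quad\text{for }\ell\geq L/2 .
\end{equation}
Choose $\ell'\in E$ within distance $h$ of $L-\log^2L$.

\begin{lem}
\label{lem:mass}
There is a deterministic kernel $\kappa=\kappa_N$ with $|\kappa(r)|\leq CL^{-2}e^{-cr/L^2}$ and $\int_0^\infty\kappa\to1$ such that the following holds for any marking with barrier at least $\ell'$. W.h.p., at every time $t\in[L^2,L^3]\cap L^{-1}\N$ such that $\sup_{s\leq t}(q_s+\Gamma^\bu_s(x))\leq L^6$,
\[
\Big|q_t\mu^\bu_t(E)-\int_0^t\kappa(r)\Gamma^\bu_{t-r}(\phi_{\ell'})dr\Big|\leq CV_0e^{-ct/L^2}+\frac{Cq_t}L+L^{-6}.
\]
\end{lem}

\begin{proof}
Let $f_r=e^{\omega_{\ell'}r}P^{\ell'}_rf_*$. Let $F(r)$ be the ratio of the left derivatives, or left differences, of $f_r$ and $\phi_{\ell'}$ at $\ell'$. Then $w_r=f_r-F(r)\phi_{\ell'}$ vanishes at $\ell'$ together with its left derivative or difference. Extended by zero, it solves
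\[
(\partial_r-\tfrac12\Delta-\omega_{\ell'})w_r=-F'(r)\phi_{\ell'}\quad\text{on all of }E,\qquad w_0=f_* .
\]
By \eqref{eq:heat} and \eqref{eq:fstar}, $F(\infty)=1+o(1)$, and for $r\geq L^2$,
\[
|F'(r)|\leq CL^{-2}e^{-cr/L^2},\qquad|w_r(x)|\leq Cxe^{-cr/L^2}.
\]
For $r\leq L^2$ we use the method of images. The contribution of a point $y\leq L/3$ to $F(r)$ is a sum over $k\in\Z$ of terms bounded by $Cy$ times second-order derivatives or differences of the free kernel, at distance at least $c|2k+1|L$ from the origin. A time derivative adds two orders or a factor $\omega_{\ell'}$. Since $\int yf_*(y)m(dy)\leq CL^3$, we get $|F|\leq C$ and $|F'|\leq CL^{-2}$. So $\kappa(r)=e^{-(\omega_{\ell'}-\omega_L)r}F'(r)$ has the stated properties, by \eqref{eq:compare} and $F(0)=0$.

Apply Lemma~\ref{lem:mart} to $v_s=e^{-(\omega_{\ell'}-\omega_L)(t-s)}w_{t-s}$, for which $\cD v_s=\kappa(t-s)\phi_{\ell'}$. The functions $v,|\nabla v|,\cD v$ are bounded by $L^C$ and supported in $[0,\ell']$, where $e^{x-L}\leq Ce^{-\log^2L}$. So the martingale, stopped when $q+\Gamma^\bu(x)$ exceeds $L^6$, has second moment at most $L^Ce^{-\log^2L}$. A union bound shows that w.h.p. it is at most $L^{-7}$ for all our values of $t$. It remains to note that, by Lemma~\ref{lem:origin},
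\[
q_t\mu^\bu_t(1-\chi)\leq Cq_t/L+\lambda_0Te^{-L/4}\Gamma^\bu_t(1).\qedhere
\]
\end{proof}

\subsection{The stationary configuration}

\begin{prop}
\label{prop:tight}
The variables $\log V_0$, $\log Z_0$ and $\sup_{t\leq L^2}|\log q_t|$ are tight.
\end{prop}

\begin{proof}
\textit{Step 1. Upper bound on the flux.} For $\ell\in[\sqrt L,L/10]$, we claim that w.h.p.
\begin{equation}
\label{eq:upper}
A_t-A_s\leq(\lambda_0+\omega_\ell)(t-s)+\ell+C\log L\qquad(0\leq s\leq t\leq2L^3).
\end{equation}
Let $f$ equal $e^x\phi_\ell(x)$ up to its maximum point in $E$, and be constant afterwards. Then $\cL f\geq-(\lambda_0+\omega_\ell)f$ and $f\leq Le^\ell\leq N^{1/5}$. Before $\tau_0$, the sum $S=\sum_if(X^i)$ lies between $cN/L$ and $NLe^\ell$. Put $\eta=N^{-1/2}$. Outside rebirths, $1/S$ has drift at most $(\lambda_0+\omega_\ell+\eta)/S$. A rebirth multiplies its conditional mean by at most $1-(1-\eta)/(N-1)$. Hence
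\[
S_t^{-1}\exp\big((1-\eta)A_t-(\lambda_0+\omega_\ell+\eta)t\big)
\]
is a supermartingale up to $\tau_0$. The maximal inequality with threshold $L^4$, applied from each integer time $s\leq2L^3$, gives \eqref{eq:upper}.

\medskip\textit{Step 2. W.h.p., $\max_iX^i_0\leq CL$.} Let $t=\lceil4L/\lambda_0\rceil$. We first check that $A_t/t\to\lambda_0$ in probability.

If $h=0$, Tough \cite{Tough} proves that $\mu_0\to\nu_{QSD}$ weakly in probability, that $\E A_1\to\frac12$, and that $\E[e^{-A_1}\mid\cF_0]=\P_{\mu_0}(\tau_\partial>1)$. Thus $\E e^{-A_1}\to e^{-1/2}$. Strict convexity gives $A_1\to\frac12$ in $L^1$, and stationarity concludes.

If $h>0$, rebirths occur at rate at most $CN$, so $A_t/t$ is bounded in $L^2$. By \eqref{eq:upper} with $\ell=\sqrt L$, it is at most $\lambda_0+o_P(1)$. Its mean is at least $\lambda_0$. Indeed, for fixed $N$, $\cV$ is almost surely bounded and $V$ is bounded below, so $\liminf_{k\to\infty}A_k/k\geq\lambda_0$, and Fatou's lemma applies. This gives the convergence.

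Now mark only the rightmost particle. Let $n_s$ be the number of marked particles, and $\sigma$ the first time one of them reaches $0$. Before $\sigma$, a rebirth multiplies the conditional mean of $1/n_s$ by at most $1-\frac1{2(N-1)}$. So $e^{A_s/2}/n_s$ is a supermartingale, and w.h.p. $A\leq3L$ before $\sigma$, because $Ne^{-3L/2}\to0$. Let $c_1>0$ be given by $\cL e^{-x}=c_1e^{-x}$. As in Lemma~\ref{lem:mart}, $e^{-A_s-c_1s}\sum_{i\text{ marked}}e^{-X^i_s}$ is a local martingale up to the move to $0$ at time $\sigma$. Hence
\[
\P(\sigma\leq t,\ A_{\sigma-}\leq3L\mid\cF_0)\leq\exp\big(3L+c_1t-\max\nolimits_iX^i_0\big).
\]
So if $C$ is large, the event $\max_iX^i_0>CL$ implies $A_t\leq3L$, up to a vanishing probability. Since $A_t/L\to4$, the claim follows.

\medskip\textit{Step 3. For each integer $R$, $\log(\Gamma_{RL^2}(x)/V_0)$ is tight.} Let $k=\lceil L\rceil$. The variables $\xi_j=\log(\cV_{(j+1)L^2}/\cV_{jL^2})$ are identically distributed and $\E e^{\xi_j}\leq1$. By Step 2, Lemma~\ref{lem:origin} and \eqref{eq:upper} with $\ell=L/10$, w.h.p. $\sum_{j<k}\xi_j\geq-CL$. On this event, $\sum_{j<k}\xi_j^-\leq CL+\sum_{j<k}e^{\xi_j}$. Therefore $\limsup_N\E[\xi_0^-\wedge K]\leq C$ for every $K$, and $\xi_0$ is tight.

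\medskip\textit{Step 4. For each integer $R$,}
\begin{equation}
\label{eq:rough}
\log V_{RL^2}-\log V_0=o_P(L),\qquad\sup_{s\leq RL^2}\log q_s=o_P(L).
\end{equation}
Let $t=RL^2$. By \eqref{eq:upper} with $\ell=\eta L$ and $\eta$ arbitrarily small, $\log q_s\leq\log q_t+o_P(L)$ uniformly in $s\leq t$. By Step 3, $\log q_t=\log V_0-\log V_t+O_P(1)$. Taking $s=0$, we get $(\log V_0-\log V_t)/L\geq-o_P(1)$. The variables $\log V_0/L$ and $\log V_t/L$ have the same law and w.h.p. lie in a fixed bounded interval. So their difference tends to $0$ in probability, and \eqref{eq:rough} follows.

\medskip\textit{Step 5. Lower bound on $q$.} Let $\ell_0=L+\log V_0$, which w.h.p. lies in $[L-5\log L,CL]$, and let $t_1=L^2$. Fix $\delta>0$. By Step 3, there is $K$ such that $\Gamma_{t_1}(x)\geq2V_0/K$ with probability at least $1-\delta$. For small $\eta>0$, Lemma~\ref{lem:mart} and $p^\infty_r(x,y)\leq Cx/r$ give, when $\ell_0\leq CL$,
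\[
\E\big[\Gamma_{t_1}(x\1_{|x-\ell_0|\leq3\eta L})\mid\cF_0\big]\leq C\eta V_0 .
\]
By \eqref{eq:rough}, w.h.p. no particle is above $\ell_0+3\eta L$ at time $t_1$. So we can fix $\eta$ such that, with probability at least $1-3\delta$ for large $N$,
\begin{equation}
\label{eq:bulk}
\Gamma_{t_1}(x\1_{x\leq\ell_0-3\eta L})\geq V_0/K .
\end{equation}
Choose $\ell\in E$ within distance $h$ of $\ell_0-2\eta L$. At time $t_1$, mark all particles below $\ell$, with barrier $\ell$. For an integer $t\in[RL^2,(R+2)L^2]$, apply Lemma~\ref{lem:mart} from time $t_1$ to $v_s=e^{\omega_L(t-s)}P^\ell_{t-s}f_*$. If $R$ is a large enough integer, depending only on $h$, then \eqref{eq:heat} gives $v_{t_1}\geq c\phi_\ell$. So $\Gamma^\bu_{t_1}(v_{t_1})\geq c\eta V_0/K$ on \eqref{eq:bulk}.

Stop the martingale at $\tau_0$, or when $q>e^{\eta L}$, or when $\Gamma(x)>LV_0$. By \eqref{eq:doob} and \eqref{eq:rough}, w.h.p. this does not happen before $(R+2)L^2$. The conditional second moment of the stopped martingale is at most
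\[
L^Ce^{\eta L}e^{\ell-L}V_0\leq L^{C}e^{-\eta L}V_0^2 .
\]
By a union bound over $t$ and \eqref{eq:fstar}, $q_t\geq\Gamma^\bu_t(f_*)\geq c\eta V_0/(2K)$ for all these $t$, with probability at least $1-4\delta$. Hence $V_0/q_t=O_P(1)$ uniformly on $I=[RL^2,(R+1)L^2]$.

\medskip\textit{Step 6. Conclusion.} By Step 5 and \eqref{eq:doob}, $V_{RL^2}=\Gamma_{RL^2}(x)/q_{RL^2}=O_P(1)$, so $V_0=O_P(1)$. Then w.h.p. $q+\Gamma(x)\leq L^6$ on $[0,(R+1)L^2]$. Lemma~\ref{lem:mass}, with all particles marked, and \eqref{eq:doob} give $\sup_Iq=O_P(V_0)$. Thus $\sup_{t\in I}|\log(q_t/V_0)|$ is tight. By stationarity, so is $\sup_{t\leq L^2}|\log q_t|$, and by Step 3 so is $\log V_{RL^2}$. Finally $Z\leq V$, and \eqref{eq:bulk} bounds $Z_{t_1}$ from below, since now $\ell_0=L+O_P(1)$.
\end{proof}

Together with \eqref{eq:doob}, this gives $\sup_{t\leq RL^2}V_t=O_P(1)$ for fixed $R$. In particular, w.h.p.
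\begin{equation}
\label{eq:flat}
\max\nolimits_iX^i_t\leq L-\tfrac12\log L\quad\text{for all }t\leq RL^2 .
\end{equation}

\begin{prop}
\label{prop:eq}
In probability, $Z_0\to1$ and $\sup_{t\leq RL^2}|q_t-1|\to0$ for each $R$. For any marking with infinite barrier and any $t_N\gg L^2$, $\mu^\bu_{t_N}(E)-Z^\bu_{t_N}\to0$ in probability.
\end{prop}

\begin{proof}
Fix $R$. By \eqref{eq:flat}, a barrier in $E\cap[L,L+h]$ w.h.p. has no effect on $[0,RL^2]$. Apply \eqref{eq:var} with $\e=\pi^2R/L$, stopping when $q$ exceeds a large constant, and then use \eqref{eq:compare}. This shows that $\Gamma^\bu_t(\phi_{\ell'})$ and $q_tZ^\bu_t$ both equal $Z^\bu_0+o_P(1)$, uniformly on $[0,RL^2]$. By Lemma~\ref{lem:mass}, uniformly over grid times in $[L^2,RL^2]$,
\[
q_t\mu^\bu_t(E)=Z_0^\bu+O(V_0e^{-ct/L^2})+o_P(1),\qquad q_t=Z_0+O(V_0e^{-ct/L^2})+o_P(1).
\]
Recall that $\log Z_0$ and $V_0$ are tight. Let $t$ be the last grid time before $RL^2$, and let $N\to\infty$ and then $R\to\infty$. Then $\mu^\bu_t(E)-Z^\bu_t\to0$ in probability. Applying this to the marking present at time $t_N-t$ proves the last claim, and marking all particles gives $Z_0\to1$. In the same iterated limit, the second identity shows that $q_{t+s}/q_t\to1$ uniformly in $s\leq R'L^2$, for any fixed $R'$. Stationarity concludes.
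\end{proof}

\subsection{Proof of Theorem~\ref{thm:limit}}

\textit{Step 1. Control of $q$ during a time $\e T$.} Fix a large $a$, put $K=e^{2a}$, and let $\e$ be small in terms of $a$. Terms $o(1)$ refer to $N\to\infty$ with all other parameters fixed. We restrict all expectations to an event of $\cF_0$, of probability tending to one, on which $V_0\leq\log L$ and $Z_0=1+o(1)$.

Take $\ell_+,\ell_-\in E$ within distance $h$ of $L+a$ and $L-3a$. Mark all particles at time $0$, with barrier $\ell_\pm$, and write $\Gamma^\pm,\mu^\pm,\cZ^\pm$ for the corresponding objects. Then $\cZ^\pm_0=1+o(1)$. Let $D^\pm_t=\sup_{0\leq s\leq t}|\cZ^\pm_s-1|$, with $D^\pm_t=0$ for $t<0$. Let $\tau_1$ be the minimum of $\e T$, of the first time a particle reaches $\ell_+$, and of the exit time of $q$ from $(1/2,K)$. By \eqref{eq:var},
\begin{equation}
\label{eq:D}
\E(D^+_{\tau_1})^2\leq Ce^{3a}\e+o(1),\qquad\E(D^-_{\tau_1})^2\leq Ce^{-a}\e+o(1).
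\end{equation}
We claim that, for a constant $C_0$ and some deterministic $\eta_N\to0$, w.h.p. for all $t\leq\tau_1$,
\begin{equation}
\label{eq:delay}
|q_t-1|\leq C_0(D^+_{t-L/2}+a\e)+\eta_N,\qquad q_t\geq1-C_0(D^-_t+a\e)-\eta_N .
\end{equation}
Proposition~\ref{prop:eq} gives this for $t\leq R_NL^2+1$, if $R_N\to\infty$ slowly enough. For later times we use Lemma~\ref{lem:mass}. By Lemma~\ref{lem:strip}, the suprema of $\cZ^\pm$ and $\Gamma^\pm(x/\ell_\pm)$ over $[0,2\e T]$ are $O_P(1)$. So w.h.p. the condition of Lemma~\ref{lem:mass} holds up to time $\tau_1+1$. By \eqref{eq:compare}, and by \eqref{eq:split} and \eqref{eq:green} with $\alpha=\sqrt L$, we have uniformly in $t\leq2\e T$
\[
\int_0^t|\kappa(r)|\,\Gamma^\pm_{t-r}(|\phi_{\ell'}-\phi_{\ell_\pm}|)\,dr\leq C\log^2L\,\big(L^{-1/2}O_P(1)+L^{-2}O_P(L)\big)=o_P(1).
\]
The part $r\leq L$ of the convolution in Lemma~\ref{lem:mass} is also $o_P(1)$. Hence, at grid times $t\in[R_NL^2,\tau_1+1]$,
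\[
|q_t\mu^\pm_t(E)-1|\leq C(D^\pm_{t-L}+a\e)+o_P(1).
\]
We have $\mu^+_t(E)=1$ before $\tau_1$, and $\mu^\pm_t(E)\leq1$ always. Bounding $q_t$ above through the previous grid time and below through the next one gives \eqref{eq:delay}.

Let $\tau$ be the minimum of $\tau_1$ and of the first time the first inequality in \eqref{eq:delay} fails. Let $\Omega_t=\Gamma^+_t(e^{(x-\ell_+)/2})$. We now prove that
\begin{gather}
\label{eq:loc}
\P(\tau<\e T)\leq Ce^{-a}\e+o(1),\qquad\E\int_0^\tau\Omega_t\,dt\leq C\e+o(1),\\
\label{eq:err}
\limsup_{N\to\infty}\E\int_0^\tau|q_t-1|\,\Omega_t\,dt=o(\e)\quad\text{as }\e\to0 .
\end{gather}
The bound on $\Omega$ follows from \eqref{eq:green}. So does the bound $Ce^{-a}\e+o(1)$ on the probability of reaching $\ell_+$ by time $\tau_1$, since $q\geq1/4$ until then. By \eqref{eq:delay}, an exit of $q$ through $K$ requires $D^+_{\tau_1}\geq cK$, and an exit through $1/2$ requires $D^-_{\tau_1}\geq c$. So \eqref{eq:D} completes the proof of \eqref{eq:loc}.

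For \eqref{eq:err}, fix $\delta>0$ and let $\sigma$ be the first time that $D^+\geq\delta$. By the first inequality in \eqref{eq:delay}, the times before $\sigma+L/2$ contribute at most $C(\delta+a\e)\e+o(1)$. By \eqref{eq:green}, for each $s\in[0,L/2]$, the later times contribute at most
\[
CK\,\E\big[\Gamma^+_{\sigma+s}(x/\ell_+)+\e\cZ^+_\sigma;\ \sigma\leq\tau\big].
\]
Average over $s$. The first term becomes $o(1)$, by \eqref{eq:split} and \eqref{eq:green} with $\alpha=L^{1/4}$. On $\{\sigma\leq\tau\}$ we have $\cZ^+_\sigma\leq C_\delta(D^+_\tau)^2$, so the second term is at most $C_{a,\delta}\e^2+o(1)$ by \eqref{eq:D}. Since $\delta$ is arbitrary, \eqref{eq:err} follows.

\medskip\textit{Step 2. Laplace transforms.} Give the particles $\cF_0$-measurable types in $\{1,\ldots,d\}$, inherited at rebirths. Let $Z^j$ be the contribution of type $j$ to $Z$. Set $\xi_t=q_t(Z^1_t,\ldots,Z^d_t)$ and $p_t=\xi_t/|\xi_t|$, where $|\xi|=\sum_j\xi_j$. For $p$ in the simplex, with $(e_j)$ the canonical basis, define
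\[
\cG f(p)=\sum_jp_j\Big[\int\Big(f(p+ze_j)-f(p)-\frac z{1+z}\partial_jf(p)\Big)\varpi_\zeta(dz)+\gamma_\zeta\partial_jf(p)\Big].
\]
Call a bounded function $f$ \textit{admissible} if, uniformly over the choice of types,
\[
\limsup_{N\to\infty}\E\big|\E[f(\xi_{\e T})\mid\cF_0]-f(\xi_0)-\e\cG f(p_0)\big|=o(\e)\quad\text{as }\e\to0 .
\]
We prove that $f(\xi)=e^{-\vartheta\cdot\xi}$ is admissible for every $\vartheta\in\R_+^d$. By \eqref{eq:Psi}, $\cG f(p)=f(p)\sum_jp_j\Psi_\zeta(\vartheta_j)$.

Let $\theta$ lie in a compact subset of $(0,\infty)$, write $y=x-L$, and put $\ell=L-\Psi_L(\theta)/\theta$. Here $\Psi_L$ is \eqref{eq:Psi} with phase $L$. By \eqref{eq:wave}, for $x\in E\cup\{0\}$ with $x\leq\ell_+$,
\[
u(y+\log\theta)=\theta(\ell-x)e^y+\rho(y),\qquad|\rho(y)|\leq C(1+y^2)e^{2y}.
\]
In this paragraph and the next, constants may depend on $a$ and $\vartheta$. We bend this travelling wave so that it vanishes at $0$, by setting
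\[
U(x)=\theta e^y\,\frac\ell\pi\sin\frac{\pi x}\ell+\rho(y)-\rho(-L).
\]
For large $N$, $0\leq U<1$ on this range. Indeed, $U-u(y+\log\theta)\to0$ for bounded $y$, and the first term of $U$ dominates when $-y$ is large. Let $\beta=\lambda_0+\omega_\ell$. By \eqref{eq:KPP}, $(\cL+\lambda_0)\rho=\lambda_0u(y+\log\theta)^2$, so
\[
\cL U+\beta U(1-U)=\lambda_0u(y+\log\theta)^2-\beta U^2+\omega_\ell\rho(y)-\beta\rho(-L)=O(L^{-2}e^{3y/2}).
\]
For $Q$ in a compact subset of $(0,\infty)$, let
\[
U_Q=\frac{QU}{1+(Q-1)U}=QU-\frac{Q(Q-1)U^2}{1+(Q-1)U}.
\]
Then $Q\partial_QU_Q=U_Q(1-U_Q)$. Since $U$, and its first two derivatives if $h=0$, are $O(e^{3y/4})$, we also have
\begin{equation}
\label{eq:res}
|\cL U_Q+\beta U_Q(1-U_Q)|\leq C(|Q-1|+L^{-2})e^{3y/2}.
\end{equation}

For each type $j$ with $\vartheta_j>0$, choose $\theta_j$ such that $\theta_je^{\e\Psi_L(\theta_j)/\theta_j}=\vartheta_j$ and
\[
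\theta_j=\vartheta_j-\e\Psi_\zeta(\vartheta_j)+O(\e^2)+o(1).
\]
This is possible for small $\e$ by the implicit function theorem. Let $\ell_j,U^j$ be the objects associated with $\theta_j$, and let $Q^j_t=q_te^{(\omega_{\ell_j}-\omega_L)t}$. If $\vartheta_j=0$, take $\theta_j=0$ and $U^j=0$. Consider the following variant of the multiplicative martingales of \cite{Neveu}:
\[
H_t=\prod_{i=1}^N(1-u_i),\qquad u_i=U^j_{Q^j_t}(X^i_t)\ \text{ if particle $i$ has type $j$}.
\]
Up to $\tau$ and outside rebirths, \eqref{eq:res} bounds the modulus of the drift of $H$ by $C(|q_t-1|+\e+L^{-2})\Omega_t$. A rebirth multiplies each $Q^j$ by $1-1/N$. This replaces each factor $1-u_i$ by $(1-u_i)/(1-u_i/N)$, and one of the new factors is then duplicated. Put $s_i=u_i/(N-u_i)$. The conditional mean of $H$ after the rebirth is exactly
\[
H\prod_i(1+s_i)\Big(1-\sum_is_i\Big)=H+O\Big(N^{-2}H\big(\textstyle\sum_iu_i\big)^2\Big)=H+O(N^{-2}),
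\]
where we used $H\leq\exp(-\sum_iu_i)$. There are at most $CNL^3$ rebirths before $\tau$, because $q_\tau\geq1/4$. So \eqref{eq:loc} and \eqref{eq:err} give, for fixed $a$,
\[
\limsup_{N\to\infty}\E\big|\E[H_\tau\mid\cF_0]-H_0\big|=o(\e).
\]

At times $0$ and $\e T$, stationarity gives \eqref{eq:flat} and $V=O_P(1)$. For $x\leq L$, both $|U-\theta e^y\phi_L|$ and $U^2$ are at most $C(e^yx/L+e^{y-L/2})$. The sum of this bound over the particles is $o_P(1)$. By \eqref{eq:compare}, $\theta_jQ^j_{\e T}=\vartheta_jq_{\e T}(1+o(1))$. Therefore
\[
H_0=e^{-\theta\cdot\xi_0}+o_P(1),\qquad H_\tau=e^{-\vartheta\cdot\xi_{\e T}}+o_P(1)\ \text{ on }\{\tau=\e T\}.
\]
Now use the first bound in \eqref{eq:loc}, whose constant does not depend on $a$, together with $|\xi_0|\to1$. Letting $N\to\infty$, then $\e\to0$, then $a\to\infty$ proves that $e^{-\vartheta\cdot\xi}$ is admissible.

\medskip\textit{Step 3. The flux and the type frequencies.} Let $f(\xi)=g(e^{-\xi_1},\ldots,e^{-\xi_d})$ with $g\in C^2([0,1]^d)$. By Step 2, the conditional first and second moments of the increments of the $e^{-\xi_j}$ are $O(\e)+o(1)$ in $L^1$. By Taylor's formula, the $\limsup$ in the definition of admissibility is thus at most $C\e\|g\|_{C^2}$ for small $\e$. Polynomials $g$ give admissible functions and are dense in $C^2$. So all such $f$ are admissible.

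Let $s\in i\R$, let $P$ be a polynomial, and let $f(\xi)=|\xi|^{-s}P(\xi/|\xi|)$. Take a smooth function $\chi_R$ of $|\xi|$ with values in $[0,1]$, equal to $1$ on $[1/2,R]$ and supported in $[1/4,2R]$. Both $f\chi_R$ and $1-\chi_R$ are of the previous form. Moreover, $|f-f\chi_R|\leq C(1-\chi_R)$ and $0\leq\cG(1-\chi_R)\leq\varpi_\zeta([R-1,\infty))$. Letting $R\to\infty$ shows that $f$ is admissible.

With $r=z/(1+z)$, we have $\cG f=\cG_sP$ on the simplex, where
\[
\cG_sP(p)=\int\Big[(1-r)^s\sum_jp_jP\big((1-r)p+re_j\big)-(1-sr)P(p)\Big]\varpi_\zeta(dz)-s\gamma_\zeta P(p).
\]
Let $c$ be a map from $\{1,\ldots,n\}$ to the set of types, and let $\pi$ be a partition. Put $P_{c,\pi}(p)=\prod_{B\in\pi}p_{c(B)}$ if $c$ is constant on each block, and $P_{c,\pi}=0$ otherwise. Expanding the product shows that $\cG_sP_{c,\pi}(p)$ is the generator of $(Y,\Pi)$ applied to $(y,\pi)\mapsto e^{sy}P_{c,\pi}(p)$ at $y=0$. So $\cG_s$ preserves the finite-dimensional span of the $P_{c,\pi}$, and
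\begin{equation}
\label{eq:dual}
e^{t\cG_s}P_{c,\pi}(p)=\E\big[e^{sY_t}P_{c,\Pi_t}(p)\mid\Pi_0=\pi\big].
\end{equation}

Split $[0,tT]$ into $k$ intervals of length $\e T$. On each of them, use stationarity, admissibility and Proposition~\ref{prop:eq}, which gives $Z\to1$ at both ends. The errors add up to $k\,o(t/k)$, and $(I+t\cG_s/k)^k\to e^{t\cG_s}$. Hence, for $P$ in this span,
\begin{equation}
\label{eq:semigroup}
\E\big[q_{tT}^{-s}P(p_{tT})\mid\cF_0\big]-e^{t\cG_s}P(p_0)\longrightarrow0\quad\text{in }L^1 .
\end{equation}

\medskip\textit{Step 4. Conclusion.} Fix $0=t_0<t_1<\cdots<t_k$ and $s_1,\ldots,s_k\in i\R$. At each time $-t_jT$, $j\geq1$, give the particles independent uniform colours in $\{1,\ldots,n\}$. The type of a particle is the list of the colours received by its ancestors. Fix maps $c_1,\ldots,c_k$ from $\{1,\ldots,n\}$ to itself. Conditionally on the particle system and the sample, the probability that the sample has these colours is
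\[
G(\Pi^N)=\prod_{j=1}^kn^{-|\Pi^N_{t_j}|}\,\1\{c_j\text{ is constant on the blocks of }\Pi^N_{t_j}\}.
\]
Conditionally on the particle system and the colours, the probability of the same event is $\prod_{l\leq n}p_0(c_1(l),\ldots,c_k(l))+o_P(1)$, by the last claim of Proposition~\ref{prop:eq}.

By \eqref{eq:flat}, the largest contribution of one particle to $Z$ at a colouring time tends to $0$. So a colouring splits each frequency into $n$ equal parts, up to $o_P(1)$. Moreover, $Y^N_{t_j}-Y^N_{t_{j-1}}$ is minus the increment of $\log q$ over $(-t_jT,-t_{j-1}T]$, up to $o_P(1)$. Condition successively on $\cF_{-t_1T},\ldots,\cF_{-t_kT}$, and apply \eqref{eq:semigroup} and \eqref{eq:dual} each time. We obtain
\[
\E\Big[e^{\sum_js_j(Y^N_{t_j}-Y^N_{t_{j-1}})}G(\Pi^N)\Big]\longrightarrow\E\Big[e^{\sum_js_j(Y_{t_j}-Y_{t_{j-1}})}G(\Pi)\Big].
\]
Every partition of $\{1,\ldots,n\}$ is the partition into level sets of some $c_j$. The functions $G$ are triangular for the refinement order, so they span all functions of $k$ partitions. L\'evy's continuity theorem ends the proof of Theorem~\ref{thm:limit}.

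\subsection{Proof of Theorem~\ref{thm:lattice}}

\textit{Step 1. Reduction to the non-constancy of $b$.} Differentiating \eqref{eq:Psi} twice gives
\begin{equation}
\label{eq:second}
\theta\int z^2e^{-\theta z}\varpi_\zeta(dz)=1-(b'+b'')(\log\theta-\zeta).
\end{equation}
If $h=0$, this yields $\varpi_\zeta(dz)=z^{-2}dz$. Let $h>0$ and assume that $b$ is not constant. Since $b$ is periodic, $b'+b''$ is not constant either, so $\varpi_\zeta$ is not a multiple of $z^{-2}dz$. Integrating \eqref{eq:second} against $e^{-\theta}d\theta$, we find that two given blocks merge at rate
\[
\int\frac{z^2}{(1+z)^2}\varpi_\zeta(dz)=1-\int_0^\infty(b'+b'')(\log\theta-\zeta)\,e^{-\theta}d\theta .
\]
The Fourier coefficients of the last integral, as a function of $\zeta$, are those of $b'+b''$ multiplied by values of Euler's Gamma function. Since that function never vanishes, the rate is not constant.

\medskip\textit{Step 2. A H\'enon map.} The rest of the proof is in the spirit of Ushiki's theorem on saddle connections of entire maps \cite{Ushiki}. Let $h>0$ and $\mathbf x(y)=(1-u(y),1-u(y+h))$. Equation \eqref{eq:KPP} reads $\mathbf x(y-h)=\mathsf H(\mathbf x(y))$, where $\mathsf H$ is a quadratic polynomial automorphism of $\C^2$ fixing $\mathbf 0=(0,0)$ and $\1=(1,1)$. We use two classical facts.

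First, $\mathbf0$ is a saddle, because the equation $e^{-h}\varrho+e^h/\varrho=2\cosh h+2h^2\lambda_0$ has one positive root on each side of $1$. The set of points whose backward orbit tends to $\mathbf0$ is therefore the image of an injective entire map $\mathbf U:\C\to\C^2$ with $\mathbf U(0)=\mathbf0$ \cite[Chapter~6]{MNTU}. It contains every $\mathbf x(y)$, since $u(+\infty)=1$.

Second, by \eqref{eq:conj}, the differential $\mathsf J$ of $\mathsf H$ at $\1$ is a Jordan block with eigenvalue $e^{-h}$. Both eigenvalues are smaller than $1$, and the square of each is smaller than the other. Hence $\mathcal K=\lim_k\mathsf J^{-k}(\mathsf H^k-\1)$ is a biholomorphism from the basin of attraction $\mathcal B$ of $\1$ onto $\C^2$ \cite[Theorem~9.1]{RR}.

\medskip\textit{Step 3. Conclusion.} Suppose that $b$ is constant. By \eqref{eq:wave},
\[
\mathcal K(\mathbf x(y))=\big((y-b)e^y,\ (y+h-b)e^{y+h}\big).
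\]
After a linear change of coordinates, $\mathcal K\circ\mathbf U=(P,Q)$, where $P$ and $Q$ are holomorphic on the open set $O=\mathbf U^{-1}(\mathcal B)$ and take the values $e^y$ and $(y-b)e^y$ at $\mathbf U^{-1}(\mathbf x(y))$. Some connected component $O_0$ of $O$ contains uncountably many of these points. By the identity theorem, $P=\exp(b+Q/P)$ on $O_0\setminus\{P=0\}$. Therefore
\[
|P|\leq\max\big(1,e^{b+|Q|}\big)\quad\text{on }O_0 .
\]

Since $0\notin O$, the set $O_0$ has a boundary point $z_*\in\C$, and $z_*\notin O$. When $z\in O_0$ tends to a boundary point, $\mathbf U(z)$ leaves every compact subset of $\mathcal B$. So $|P|+|Q|\to\infty$, and hence $|Q|\to\infty$. In a small disc around $z_*$, the function equal to $1/Q$ on $O_0$ and to $0$ elsewhere is thus continuous, and holomorphic outside its zero set. By Rad\'o's theorem it is holomorphic. It is not identically zero, so $O_0$ contains a punctured disc around $z_*$.

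On a small circle around $z_*$, the entire maps $\mathsf H^k\circ\mathbf U$ converge uniformly to $\1$. By the maximum principle, they also converge to $\1$ at $z_*$. This means that $z_*\in O$, a contradiction. The proof of Theorem~\ref{thm:lattice} is complete.

\end{document}
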